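\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\Aut}{\textup{Aut}}
\newcommand{\SU}{\textup{SU}}
\newcommand{\SL}{\textup{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Congruence subgroups and fake projective planes]
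{A congruence subgroup theorem for fake projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J29, 14G35, 20H05}

\begin{abstract}
Let $\Gamma\subset\SU(2,1)$ be a congruence lattice defined by a cubic division algebra over an imaginary quadratic field. Suppose that its level at an odd prime $r$ ramified in that field is the parahoric subgroup with reductive quotient $\SL_2(\bbF_r)$. We prove that every normal subgroup of $\Gamma$ of finite index prime to $r$ is a congruence subgroup. For Keum's fake projective plane this determines all Galois coverings of degree prime to $7$: their groups are the finite quotients of an explicit $2$-adic analytic pro-$2$ group, and none of them carries a holomorphic $1$-form.
\end{abstract}

\maketitle

A \emph{fake projective plane} is a smooth complex projective surface $X\ne\bbP^2$ with Betti numbers $1,0,1,0,1$. It is a quotient $\Pi\backslash\bbB$ of the complex $2$-ball. Prasad and Yeung \cite{PY} and Cartwright and Steger \cite{CS} have listed the possible groups $\Pi$. Each is an arithmetic lattice attached to a division algebra of degree $3$.

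Much of the known geometry of these surfaces rests on information about finite quotients of $\Pi$. An example is Keum's vanishing theorem \cite{K17}, which produces the exceptional sequences predicted in \cite{GKMS} on the planes with $9$ or $21$ automorphisms. It uses the group $H_1(X,\bbZ)$, found by computer from a presentation of $\Pi$. Stover \cite{St} used explicit coverings to compare the profinite completions of the groups $\Pi$.

Such computations reach only finitely many quotients. The congruence quotients can be studied all at once through automorphic forms, and Rogawski \cite{Ro} proved that the corresponding coverings have $b_1=0$. Little is known about the others. Serre's conjecture predicts an infinite congruence kernel for arithmetic lattices in $\SU(2,1)$. This holds for lattices defined by hermitian forms, because they have coverings with $b_1>0$ \cite{Ka}. For division algebras the problem is open in general (see \cite{DMPV}).

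We show that, for infinitely many commensurability classes, a suitable lattice has \emph{only} congruence quotients once a single prime is excluded.

Let $E$ be an imaginary quadratic field and $D$ a central division algebra of degree $3$ over $E$ with an involution of the second kind. Let $G$ be its special unitary group, and assume $G(\bbR)\cong\SU(2,1)$. Let $r$ be an odd prime that ramifies in $E$. The group $G(\bbQ_r)$ has two classes of maximal parahoric subgroups, with reductive quotients $\SL_2(\bbF_r)$ and $\mathrm{PGL}_2(\bbF_r)$. Fix one of the first kind and call it $P$. For a compact open subgroup $K\subset G(\bbA_f^r)$ put
$$\Gamma=G(\bbQ)\cap(P\times K),\qquad \Gamma_r=G(\bbQ)\cap K .$$
Thus $\Gamma$ is a cocompact lattice in $\SU(2,1)$, and $\Gamma_r$ is obtained from it by inverting $r$.

\begin{theorem}\label{main}
\begin{enumerate}
\item Every normal subgroup of $\Gamma$ of finite index prime to $r$ is a congruence subgroup.
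\item If $K$ is small in the sense of Subsection \ref{moduli}, then $\Gamma\backslash\bbB$ has a smooth projective reduction over $\overline{\bbF}_r$ whose \'etale fundamental group is $K$.
\end{enumerate}
\end{theorem}

We know of no earlier lattice in $\SU(2,1)$ for which such a statement has been proved. The theorem says nothing about quotients of order divisible by $r$ in characteristic zero, so it does not decide Serre's conjecture.

By \emph{Keum's plane} we mean the fake projective plane with $21$ automorphisms constructed in \cite{K06}. Theorem \ref{main} applies to it with $r=7$.

\begin{theorem}\label{main2}
Let $X$ be Keum's plane. Let $\Delta$ be a central division algebra of degree $3$ over $\bbQ_2$, and $\mathfrak P$ the maximal ideal of its maximal order. The maximal prime-to-$7$ quotient of the \'etale fundamental group of $X$ is the pro-$2$ group
$$K_2=\{g\in1+\mathfrak P:\ \mathrm{Nrd}(g)=1\}.$$
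In particular every finite quotient of $\pi_1(X)$ of order prime to $7$ is a $2$-group, and $X$ has no connected \'etale covering of degree $3$, $5$ or $6$.
\end{theorem}

\begin{corollary}\label{cor}
Let $X=\Pi\backslash\bbB$, where $\Pi\subset\mathrm{PU}(2,1)$ is a torsion-free lattice containing the image of a group $\Gamma$ as above. Every connected finite \'etale Galois covering $Y\to X$ of degree prime to $r$ satisfies
$$H^1(Y,\cO_Y)=0$$
and has Picard number $1$.
\end{corollary}

The proof of Theorem \ref{main} has two parts. The first takes place in characteristic $r$, where $\Gamma\backslash\bbB$ has a smooth reduction by an observation of Richarz \cite{A}. The supersingular locus is an ample union of rational curves, and an \'etale covering is trivial along each of them. We deduce that the covering is invariant under all Hecke correspondences at $r$, so that its monodromy extends from $\Gamma$ to $\Gamma_r$. The model for this step is Ihara's theorem \cite{I} on coverings of modular curves in which the supersingular points split. Here the rational curves make the splitting condition automatic. They are analogues of Moret-Bailly's pencils \cite{MB}, and the supersingular locus was described by Wu \cite{W}.

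The second part shows that $\Gamma_r$ has the congruence subgroup property. Every coset of a subgroup of finite index in $\Gamma_r$ contains elements that fix a point of the ball, and we apply the reciprocity law of complex multiplication to these points. The use of centralizers of regular elements follows the centrality criteria of Prasad and Rapinchuk \cite{PR3}. The last step quotes their computation of the metaplectic kernel and the Margulis--Platonov conjecture, proved in the recent preprint \cite{OAI}. The vanishing of $H^1$ in Corollary \ref{cor} does not depend on that preprint (Remark \ref{noMP}).

\bigskip
{\bf Notation}
\begin{itemize}
\item $\bbA_f$, $\bbA_f^r$: the finite ad\`eles of $\bbQ$, with and without the factor at $r$
\item $\pi=\sqrt{-d}$, where $E=\bbQ(\sqrt{-d})$ with $d$ squarefree; it is a uniformizer of $E_r$
\item $\breve E$: the completed maximal unramified extension of $E_r$, with a fixed $E$-embedding of its algebraic closure in $\bbC$
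\item $\breve O$, $k=\overline{\bbF}_r$: the ring of integers and the residue field of $\breve E$
\item $\tG$: the group of unitary similitudes of $D$, with derived group $G$
\item $H$: a finite group; $H$-torsors are \'etale and need not be connected
\end{itemize}

\section{Preliminaries}

\begin{lemma}\label{section}
Let $T$ be a scheme of finite type over $k$, let $I\to T$ be finite \'etale, and let $s:T(k)\to I(k)$ be a set-theoretic section. Suppose that $T$ is covered by the images of finitely many proper morphisms $T_i\to T$, and that each composite $T_i(k)\to I(k)$ comes from a $T$-morphism $T_i\to I$. Then $s$ comes from a unique section of $I\to T$.
\end{lemma}

\begin{proof}
The union $\Sigma$ of the images of the $T_i$ in $I$ is closed. Give it the reduced structure. Then $\Sigma\to T$ is finite, unramified and bijective on $k$-points, so it is an isomorphism onto $T_{\rm red}$. A section of an \'etale morphism extends uniquely from $T_{\rm red}$ to $T$.
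\end{proof}

\begin{lemma}\label{lefschetz}
Let $Z$ be an ample effective divisor on a smooth connected projective surface $S$ over $k$, and let $I\to S$ be finite \'etale. Every section of $I$ over $Z$ extends to $S$.
\end{lemma}

\begin{proof}
An ample divisor on a surface is connected. Hence the section lies in one component $I_0$ of $I$, and it is the whole inverse image of $Z$ in $I_0$. So $I_0\to S$ has degree one.
\end{proof}

\subsection{The tree}\label{tree}

Let $N$ be a hermitian space of dimension $3$ over $\breve E$. Call a lattice $M\subset N$ \emph{symplectic} if $\pi M^\vee\subset M\subset M^\vee$ and $M^\vee/M$ has length $2$. The Bruhat--Tits tree of $\SU(N)$ has the self-dual lattices $\Lambda$ and the symplectic lattices $M$ as vertices, and the inclusions $M\subset\Lambda$ as edges.

The neighbours of $M$ correspond to the lines in $M^\vee/M$. The neighbours of $\Lambda$ are the inverse images of the planes $\ell^\perp$, where $\ell$ runs over the conic of isotropic lines in the quadratic space $\Lambda/\pi\Lambda$. In both cases they are parametrized by $\bbP^1(k)$.

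Two symplectic lattices at distance $2j$ have elementary divisors $\pi^j,1,\pi^{-j}$. Hence
\begin{equation}\label{dist}
\mathrm{dist}(M,M')\le2\iff \pi M\subset M'\subset\pi^{-1}M .
\end{equation}

The algebra $D$ splits at $r$. So $G(\bbQ_r)$ is the special unitary group of a hermitian space over $E_r$, and $P$ is the stabilizer of a symplectic lattice in that space.

\subsection{The Shimura surface}\label{moduli}

We call $K$ \emph{small} if $K=\tK\cap G(\bbA_f^r)$ for a neat compact open subgroup $\tK\subset\tG(\bbA_f^r)$. Small subgroups form a basis of neighbourhoods of the identity. Assume that $K$ is small, and let $\widetilde P\subset\tG(\bbQ_r)$ be the stabilizer of the symplectic lattice.

The Shimura surface
$$\tG(\bbQ)\backslash\,\bbB\times\tG(\bbA_f)/\widetilde P\tK$$
is of PEL type and has reflex field $E$ \cite{Ko}. Let $\cS^{\rm naive}$ be its model over $\breve O$ defined in \cite[Chapter 6]{RZ}. It classifies abelian schemes $A$ of dimension $9$, up to isogeny prime to $r$, together with:
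\begin{itemize}
\item an action of a maximal $\bbZ_{(r)}$-order of $D^{\rm op}$ satisfying the determinant condition;
\item a polarization up to $\bbZ_{(r)}^\times$, whose kernel has the type given by the symplectic lattice;
\item a level structure modulo $\tK$.
\end{itemize}
This scheme is projective because $D$ is a division algebra, and the determinant $\omega$ of its Hodge bundle is ample. The closure $\cS$ of its generic fibre is \emph{smooth} over $\breve O$, by Richarz's result \cite[Proposition 4.16]{A} on the local model.

Let $\cX$ be the connected component of $\cS$ containing the points $[z]:=[z,1]$, $z\in\bbB$. Write $X_\bbC$ and $X_k$ for its geometric fibres. They are connected.

An \emph{$r$-isogeny} $\varphi:x\to y$ between points of $\cS$ is a $D^{\rm op}$-linear quasi-isogeny $A_x\to A_y$ that respects the level structures, and respects the polarizations up to $\bbZ_{(r)}^\times$. The $r$-isogenies between points of $\cX$ for which $r^n\varphi$ and $r^n\varphi^{-1}$ are integral at $r$ form a scheme $R_n$. It is proper over $\breve O$ and has two projections $p_1,p_2$ to $\cX$.

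Let $g\in\tG(\bbQ)\cap\tK$ have a multiplier that is a unit at $r$. The multiplier is then a positive unit of $\bbZ$, so it is $1$. The reduced norm of $g$ has norm $1$ and is a unit away from the single prime above $r$. So it is a root of unity, and it is $1$ by neatness. Thus $g\in\Gamma_r$.

It follows that $X_\bbC=\Gamma\backslash\bbB$, and that the $r$-isogenies between its points are the
$$\varphi_{\gamma,z}:[z]\to[\gamma z],\qquad \gamma\in\Gamma_r,\ z\in\bbB .$$
They compose as in $\Gamma_r$, and $\varphi_{\gamma,z}$ is the identity exactly when $\gamma\in\Gamma$.

An \emph{equivariant} $H$-torsor on $\cX$, or on one of its fibres, is an $H$-torsor $Y$ with compatible isomorphisms $s:p_1^*Y\to p_2^*Y$ over all the $R_n$, such that $s(\psi\varphi)=s(\psi)s(\varphi)$.

\begin{lemma}\label{equivariant}
Isomorphism classes of equivariant $H$-torsors $(Y,s)$ on $X_\bbC$ correspond bijectively to conjugacy classes of homomorphisms $\rho:\Gamma_r\to H$. The monodromy of $Y$ is $\rho|_\Gamma$. If $t\in\Gamma_r$ fixes $z$, then $s(\varphi_{t,z})$ is the identity if and only if $\rho(t)=1$.
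\end{lemma}

\begin{proof}
Trivialize the pull-back of $Y$ to $\bbB$. Then $s(\varphi_{\gamma,z})$ is left multiplication by an element $\rho(\gamma)\in H$, which by continuity does not depend on $z$. The multiplicativity of $s$ says that $\rho$ is a homomorphism. Conversely, the same formula defines $s$ on $\Gamma\backslash(\bbB\times H)$.
\end{proof}

Let $x\in\cS^{\rm naive}(k)$. By Morita equivalence, the covariant Dieudonn\'e module of $A_x$ is the third power of a symplectic lattice $M_x$ in a hermitian space $N_x$ of dimension $3$ over $\breve E$. Put
$$\tau=\pi V^{-1},$$
where $V$ is the Verschiebung. This is a Frobenius-semilinear similitude of $N_x$ with unit multiplier, so it acts on the tree and preserves the two types of vertices.

By \eqref{dist}, a symplectic lattice $M\subset N_x$ is a Dieudonn\'e module if and only if $\mathrm{dist}(M,\tau M)\le2$. We then call $M$ \emph{admissible}. The determinant condition holds automatically for such $M$, because $M/VM$ has length $3$. We call $x$ \emph{special} if $\tau M_x=M_x$.

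\begin{lemma}\label{points}
\begin{enumerate}
\item $\cS(k)=\cS^{\rm naive}(k)$, and there are only finitely many special points.
\item For $x\in\cS(k)$, the $r$-isogenies $\varphi:x\to y$ with $y\in\cS(k)$ correspond bijectively to the admissible lattices in $N_x$, by $\varphi\mapsto\varphi^{-1}(M_y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a symplectic lattice $M$. The $k$-points of the naive local model are the lattices $\pi^2M\subset\mathcal F\subset M$ with $\pi^{-1}\mathcal F$ symplectic. By \eqref{dist} they are the vertices at distance $0$ or $2$ from $M$.

The vertices at distance $2$ form one orbit of the parahoric group. This orbit has dimension $2$ and its closure contains the remaining point. The special fibre of the flat local model is closed, invariant and of dimension $2$, so it contains both orbits. The special points correspond to the one-point orbit. Both assertions now follow from the local model diagram.

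(2) This follows from (1) and Dieudonn\'e theory.
\end{proof}

\subsection{The congruence kernel}\label{kernel}

Let $\widehat G$ be the completion of $G(\bbQ)$ with respect to the subgroups of finite index of $\Gamma_r$. There is an exact sequence
$$1\to C\to\widehat G\to G(\bbA_f^r)\to1$$
with $C$ profinite. Every subgroup of finite index of $\Gamma_r$ is a congruence subgroup if and only if $C=1$.

Write $G(\bbA_f^r)=G_{\rm is}\times G_{\rm an}$. Here $G_{\rm an}$ is the product of the finitely many compact groups $G(\bbQ_v)$, and $G_{\rm is}$ is the restricted product of the others. We quote two results.

\medskip
\noindent{\bf (MP)} (\cite{OAI}) \emph{Every noncentral normal subgroup of $G(\bbQ)$ is the inverse image of an open normal subgroup of $G_{\rm an}$.}

\medskip
\noindent Since $G(\bbQ)$ is dense in $\widehat G$, it follows that every open subgroup of finite index of $\widehat G$ contains $C$.

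\medskip
\noindent{\bf (PR)} (\cite{PR1}; see \cite[Theorems 2 and 3]{PR2}) \emph{If {\rm (MP)} holds and $C$ is central in $\widehat G$, then $C=1$.}

\medskip
\noindent Indeed $C$ is then dual to the metaplectic kernel of $G$ for the set $\{\infty,r\}$, which is trivial because $G$ is isotropic at $r$. For our groups \cite{PR1} uses an auxiliary hypothesis, Conjecture (U), which is a consequence of (MP).

\section{Proof of Theorem \ref{main}}

We assume that $K$ is small until the last paragraphs of this section.

\subsection{The supersingular locus}

Call $x\in\cS(k)$ \emph{supersingular} if $N_x$ is isoclinic. Equivalently, $\tau$ fixes a vertex of the tree.

Let $F:A\to A^{(r)}$ be the Frobenius isogeny of the universal abelian scheme over $\cS_k$, and put $\Phi=\pi^{-1}F$. Give $A^{(r)}$ its natural action and polarization, and the level structure transported by $\Phi$. This defines a $k$-morphism $f:\cS_k\to\cS_k$, which is bijective on $k$-points.

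The multiplier of $\Phi$ is $r/d\in\bbZ_{(r)}^\times$. So we obtain a family of $r$-isogenies
$$\Phi_x:x\to f(x).$$
Under Lemma \ref{points}, $\Phi_x$ corresponds to the lattice $\tau M_x$. In particular $f$ fixes the special points.

\begin{lemma}\label{lattices}
Let $x\in\cS(k)$.
\begin{enumerate}
\item If $x$ is not supersingular, every $r$-isogeny with source $x$ is equal to $\Phi^j:x\to f^j(x)$ for a unique $j\in\bbZ$, and $\mathrm{dist}(M_x,\tau^jM_x)=2|j|$.
\item If $x$ is supersingular, the vertices fixed by $\tau$ form an $(r+1)$-regular subtree. The admissible lattices are exactly the neighbours of the fixed self-dual lattices.
\item Let $\Lambda\subset N_x$ be a fixed self-dual lattice. There are a non-constant morphism $c_\Lambda:\bbP^1\to\cS_k$ and a family of $r$-isogenies $x\to c_\Lambda(a)$ whose lattices $M(a)$ run exactly once through the neighbours of $\Lambda$. Moreover $\tau M(a)=M(F_\Lambda(a))$ for a morphism $F_\Lambda:\bbP^1\to\bbP^1$.
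\end{enumerate}
\end{lemma}

\begin{proof}
(1) The automorphism $\tau$ of the tree is hyperbolic, with even translation length $l>0$. It moves a vertex $M$ by $l$ plus twice the distance from $M$ to its axis. Since $M_x$ is admissible, $l=2$. The admissible lattices are therefore the symplectic vertices on the axis, and these are the $\tau^jM_x$.

(2) On the projective line of neighbours of a fixed vertex, $\tau$ acts as a Frobenius map. By Lang's theorem it has $r+1$ fixed points there. Any vertex is moved by twice its distance from the fixed subtree. So an admissible lattice is either fixed or adjacent to a fixed vertex, and in both cases it has a fixed neighbour. The converse is clear.

(3) Let $A_\Lambda$ be the abelian variety isogenous to $A_x$ that corresponds to $\pi\Lambda$. Frobenius and Verschiebung both kill $\Lambda/\pi\Lambda$, so the $r$-part of $A_\Lambda[\pi]$ is $\alpha_r^9$. Over any base, the flat subgroup schemes of $\alpha_r^9$ correspond to the subbundles of its Lie algebra.

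The planes $\ell^\perp$ therefore define a flat subgroup scheme over a conic, stable under the order. Dividing by it gives an abelian scheme over $\bbP^1$. Its Dieudonn\'e modules are the neighbours of $\Lambda$, each occurring once.

The conditions on the polarization and on the determinant are closed and hold at every $k$-point. So they hold on the reduced scheme $\bbP^1$. We obtain a morphism to $\cS^{\rm naive}$, which factors through $\cS_k$ by Lemma \ref{points}. It is not constant, since its image contains both special and non-special points. The map $F_\Lambda$ is the Frobenius map used in (2).
\end{proof}

\begin{proposition}\label{ample}
The supersingular points of $X_k$ form an ample reduced divisor $Z$, which is a finite union of images of maps $c_\Lambda$. Moreover $f(X_k)=X_k$.
\end{proposition}

\begin{proof}
We first find one supersingular point. All hermitian spaces of dimension $3$ over $E_r$ are similar. In particular ours is similar to $E_r\otimes L$ with the trace form, where $L/\bbQ_r$ is the unramified cubic extension. Hence the elements of $G(\bbQ_r)$ with irreducible characteristic polynomial form a non-empty open set.

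By weak approximation, some $t\in G(\bbQ)$ lies in this set and has an isolated fixed point $z\in\bbB$. The point $[z]$ has complex multiplication, so it is algebraic and has a reduction $x\in X_k(k)$. The cubic field $E_r(t)$ acts on every slope component of $N_x$. Each component thus has dimension divisible by $3$, and $x$ is supersingular.

By Lemma \ref{lattices}, every supersingular point lies on one of the $r+1$ curves $c_\Lambda$ through some special point. There are finitely many special points, so $Z$ is a non-empty finite union of such curves. Since $X_k$ contains a special point, $f$ preserves $X_k$.

It remains to prove that $Z$ is ample. For $\gamma\in G(\bbQ)\cap P$, consider the two maps
$$q_1,q_2:(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash\bbB\to X_\bbC,\qquad z\mapsto[z],\quad z\mapsto[\gamma z].$$
This is a Hecke correspondence prime to $r$. It extends to a finite \'etale correspondence on $\cX$, and the two pulled-back abelian schemes are related by an isogeny prime to $r$. Therefore $q_1^*Z=q_2^*Z$ and $q_1^*\omega\cong q_2^*\omega$.

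A harmonic $2$-form $\alpha$ on $X_\bbC$ with $q_1^*\alpha=q_2^*\alpha$ for all such $\gamma$ is invariant under the dense subgroup $G(\bbQ)\cap P$ of $\SU(2,1)$. So it is a multiple of the K\"ahler form. By smooth proper base change, the classes in $H^2(X_k,\bbQ_\ell)$ with $q_1^*\alpha=q_2^*\alpha$ for all $\gamma$ also form a line (here $\ell\neq r$).

Hence $Z$ is numerically a multiple of the ample bundle $\omega$. The multiple is positive because $Z$ is effective and non-zero.
\end{proof}

\subsection{Extension to $\Gamma_r$}

\begin{proposition}\label{extension}
Every homomorphism $\Gamma\to H$ that factors through a continuous homomorphism $\pi_1^{\text{\'et}}(X_k)\to H$ extends to a homomorphism $\Gamma_r\to H$.
\end{proposition}

\begin{proof}
Let $Y$ be the corresponding $H$-torsor on $X_k$. It lifts uniquely to $\cX$. By Lemma \ref{equivariant} it is enough to make this lift equivariant.

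\medskip
{\bf Step 1: supersingular isogenies.} The torsor $c_\Lambda^*Y$ is trivial, because $\bbP^1$ is simply connected. This gives canonical isomorphisms between its fibres.

Let $\varphi:x\to y$ be an $r$-isogeny between points of $Z$, and use it to identify $N_x$ with $N_y$. By Lemma \ref{lattices}(2), the fixed self-dual lattices and the admissible lattices together form a subtree. Choose a path
$$M_x=M_0,\ \Lambda_1,\ M_1,\ \ldots,\ \Lambda_m,\ M_m=M_y$$
in it. Let $s(\varphi):Y_x\to Y_y$ be the composite of the canonical isomorphisms along $c_{\Lambda_1},\ldots,c_{\Lambda_m}$.

Removing a backtracking from the path does not change this composite. Since we are in a tree, $s(\varphi)$ does not depend on the path. Hence $s(\psi\varphi)=s(\psi)s(\varphi)$.

Two fixed self-dual lattices $\Lambda,\Lambda'\subset N_x$ give a family of $r$-isogenies
\begin{equation}\label{family}
c_\Lambda(a)\to c_{\Lambda'}(a'),\qquad (a,a')\in\bbP^1\times\bbP^1 .
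\end{equation}
On this family $s$ is constant with respect to the trivializations of $c_\Lambda^*Y$ and $c_{\Lambda'}^*Y$. So it is given there by a morphism.

\medskip
{\bf Step 2: Frobenius.} For $x\in Z(k)$ we now have an isomorphism $s(\Phi_x):Y_x\to Y_{f(x)}$. Along $c_\Lambda$ it is given by a morphism, namely the restriction of \eqref{family}, with $\Lambda'=\Lambda$, to the graph of $F_\Lambda$.

By Lemma \ref{section}, these isomorphisms form a section over $Z$ of the finite \'etale $X_k$-scheme $\mathrm{Isom}_H(Y,f^*Y)$. By Proposition \ref{ample} and Lemma \ref{lefschetz}, the section extends to an isomorphism
$$u:Y\to f^*Y$$
on all of $X_k$. Write $u^j:Y_x\to Y_{f^j(x)}$, $j\in\bbZ$, for its iterates.

If $x$ is not supersingular, define $s(\Phi^j)=u^j$. By Lemma \ref{lattices}(1), $s$ is now defined on every $r$-isogeny between $k$-points of $X_k$, and it is multiplicative. By the construction of $u$, the formula $s(\Phi^j)=u^j$ holds at the supersingular points too.

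\medskip
{\bf Step 3: $s$ is algebraic.} Fix $n$. For an isogeny in $R_n(k)$, the distance between $M_x$ and $M_y$ is bounded in terms of $n$.

If $x$ is not supersingular, the isogeny belongs to one of finitely many families $\Phi^j$ or $(\Phi^j)^{-1}$, $j\ge0$, each parametrized by $X_k$.

If $x$ is supersingular, the isogeny belongs to a family \eqref{family} in which $\Lambda$ is adjacent to the lattice of a special point and $\Lambda'$ is at bounded distance from $\Lambda$. There are finitely many such families, because the special points are finite in number and the fixed subtrees are locally finite.

On each of these families $s$ is given by a morphism. The members that lie in $R_n$ form a closed subscheme of the proper parameter space \cite[Proposition 2.9]{RZ}. Lemma \ref{section} now shows that $s$ is a section of $\mathrm{Isom}_H(p_1^*Y,p_2^*Y)$ over the special fibre of $R_n$.

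\medskip
{\bf Step 4: lifting.} Over a proper $\breve O$-scheme, a section of a finite \'etale covering extends uniquely from the special fibre. So $s$ extends to each $R_n$, compatibly in $n$. Uniqueness on the proper schemes $R_n\times_\cX R_m$ shows that the extension is multiplicative. Thus the lift of $Y$ is equivariant.
\end{proof}

\subsection{Subgroups of finite index in $\Gamma_r$}

Let $\Gamma_0$ be a normal subgroup of finite index in $\Gamma_r$.

\begin{lemma}\label{CM}
Let $v\ne r$ be a prime such that $G(\bbQ_v)$ is not compact. There are
\begin{itemize}
\item an element $g_0\in G(\bbQ_v)$ that generates an unbounded subgroup,
\item an element $\gamma\in G(\bbQ)$ with $\gamma g_0\in P\times K$, and
\item an open set $\Omega\subset G(\bbQ_v)$ of regular elements, with $1$ in its closure,
\end{itemize}
such that $\gamma t\gamma^{-1}\in\Gamma_0$ for every $t\in\Gamma_0\cap\Omega$ that fixes a point of $\bbB$.
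\end{lemma}

\begin{proof}
Put $H=\Gamma_r/\Gamma_0$, and let $(Y,s)$ be the corresponding equivariant torsor on $X_\bbC$. The Shimura surface and its $r$-isogenies are defined over $E$, and the surface has finitely many components. Since $\Gamma_r$ is finitely generated, Lemma \ref{equivariant} shows that $X_\bbC$ carries finitely many equivariant $H$-torsors up to isomorphism. So there is an integer $n\ge1$ such that, for every $\sigma\in\Aut(\bbC/E)$, the power $\sigma^n$ preserves $X_\bbC$ and the class of $(Y,s)$.

\medskip
{\bf Choice of $g_0$, $\gamma$ and $\Omega$.} Let $v'$ be a place of $E$ above $v$, with uniformizer $\varpi$. The algebra $D$ splits at $v$, so $\tG$ is quasi-split over $\bbQ_v$. Let $\tT_0$ be its diagonal torus.

Over $E_{v'}$ this torus has exactly three cocharacters in the class of the Hodge cocharacter, one for each eigenline. Choose one of them, $\mu_0$. If $v$ does not split in $E$, choose it for an isotropic eigenline. Put
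$$b=\mathrm{N}_{E_{v'}/\bbQ_v}\,\mu_0(\varpi)\in\tT_0(\bbQ_v).$$
Up to the centre and inversion, $b$ is $\mathrm{diag}(\varpi,1,1)$ if $v$ splits, and $\mathrm{diag}(\varpi,1,\bar\varpi^{-1})$ otherwise.

The centre of $\tG$ is $\mathrm{Res}_{E/\bbQ}\mathbb G_m$. Its $\bbQ_v$-points and $G(\bbQ_v)$ generate a subgroup of finite index in $\tG(\bbQ_v)$, and the ray class groups of $E$ are finite. Hence for some positive multiple $m$ of $n$ we have
$$b^m=g_0c,\qquad g_0\in G(\bbQ_v),\qquad c\in E^\times\cdot(\bbA_{E,f}^\times\cap\widetilde P\tK).$$
The element $g_0$ generates an unbounded subgroup. Strong approximation gives $\gamma$.

Put $K_v=K\cap G(\bbQ_v)$. Let $\Omega$ be the set of conjugates of the regular elements of $\tT_0(\bbQ_v)\cap G(\bbQ_v)$ by elements $h\in K_v\cap g_0K_vg_0^{-1}$. It is open and has $1$ in its closure. For such $h$,
\begin{equation}\label{close}
hg_0h^{-1}\in g_0K_v .
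\end{equation}

\medskip
{\bf Reciprocity.} Let $t\in\Gamma_0\cap\Omega$ fix $z\in\bbB$. Its centralizer $\tT\subset\tG$ is a maximal torus, equal over $\bbQ_v$ to $h\tT_0h^{-1}$ with $h$ as above.

Since $D$ is a division algebra, $E(t)$ is a cubic field extension of $E$. Embed it in $\bbC$ by the eigenvalue of $t$ on the line $z$. The Hodge cocharacter $\mu_z$ factors through $\tT$ and is defined over $E(t)$.

The place $v'$ splits completely in $E(t)$. The three embeddings $E(t)\to E_{v'}$ carry $\mu_z$ to the three cocharacters of $\tT$ in its class. So one of them, belonging to a place $w$, carries $\mu_z$ to $h\mu_0h^{-1}$. The reflex norm of the id\`ele that is $\varpi$ at $w$ and $1$ elsewhere is then $hbh^{-1}$.

By the main theorem of complex multiplication \cite[\S\S11, 12, 14]{Mi}, there is $\sigma\in\Aut(\bbC/E(t))$ such that $\sigma^m$ carries the point $[z,1]$, with its self-isogeny $t$, to the point $[z,hb^mh^{-1}]$, with its self-isogeny $t$. By \eqref{close} and the choice of $c$ and $\gamma$,
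$$[z,hb^mh^{-1}]=[z,g_0]=[\gamma z,1].$$
In the last description the self-isogeny is $\gamma t\gamma^{-1}$. Thus $\gamma t\gamma^{-1}\in\Gamma_r$ and
$$\sigma^m(\varphi_{t,z})=\varphi_{\gamma t\gamma^{-1},\,\gamma z}.$$

Since $t\in\Gamma_0$, the map $s(\varphi_{t,z})$ is the identity. Since $\sigma^m$ preserves the class of $(Y,s)$, the map $s(\varphi_{\gamma t\gamma^{-1},\gamma z})$ is the identity as well. By Lemma \ref{equivariant}, $\gamma t\gamma^{-1}\in\Gamma_0$.
\end{proof}

\begin{proposition}\label{CSP}
Every subgroup of finite index of $\Gamma_r$ is a congruence subgroup.
\end{proposition}

\begin{proof}
By (PR) it is enough to show that $C$ is central in $\widehat G$. Let $\widehat\Gamma_0$ be the closure of $\Gamma_0$ in $\widehat G$, and put $C_0=C\cap\widehat\Gamma_0$. This is an open normal subgroup of $C$. Its normalizer in $\widehat G$ contains the closure of $\Gamma_r$. So the normalizer is the inverse image of an open subgroup $U\subset G(\bbA_f^r)$ containing $K$.

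\medskip
{\bf Claim}: $U$ contains $G_{\rm is}$.

\medskip\noindent
Take $v,g_0,\gamma,\Omega$ as in Lemma \ref{CM}. The group $\Gamma_1=\Gamma_0\cap\gamma^{-1}\Gamma_0\gamma$ has finite index in $\Gamma_r$. Since $G(\bbQ_r)$ is not compact, strong approximation shows that $\Gamma_r$ is dense in $G(\bbR)\times K$. As $G(\bbR)$ is connected, the closure of $\Gamma_1$ there is $G(\bbR)\times K_1$ for an open subgroup $K_1\subset K$.

Let $a\in\Gamma_0\cap K_1$. The coset $a\Gamma_1\subset\Gamma_0$ is dense in $G(\bbR)\times K_1$. The regular elliptic elements form a non-empty open subset of $G(\bbR)$. So the coset contains an element $t\in\Omega$ that fixes a point of $\bbB$. By Lemma \ref{CM} we have $t\in\Gamma_1$, and hence $a\in\Gamma_1$. This proves
$$\Gamma_0\cap K_1\subset\gamma^{-1}\Gamma_0\gamma .$$

Take closures in $\widehat G$ and intersect with $C$. We get $C_0\subset\gamma^{-1}C_0\gamma$. The two groups have the same finite index in $C$, so they are equal. Thus $\gamma\in U$, and therefore $g_0\in U$.

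By a theorem of Tits \cite{P}, the only unbounded open subgroup of $G(\bbQ_v)$ is the whole group. Hence $G(\bbQ_v)\subset U$. This holds for every non-compact factor, and the Claim follows because $U$ is closed.

\medskip
Since $G_{\rm an}$ is compact, $U$ has finite index. The intersection $C_1$ of the conjugates of $C_0$ is therefore open in $C$ and normal in $\widehat G$. Work in $\widehat G/C_1$. Let $Q=C/C_1$, a finite group, and let $G_1,G_2$ be the inverse images of $G_{\rm is},G_{\rm an}$.

The centralizer of $Q$ is open of finite index, so it contains $Q$ by (MP). The group $G_{\rm is}$ has no proper open subgroup of finite index. Hence $G_1$ centralizes $Q$.

Conjugation by an element of $G_2$ multiplies each element of $G_1$ by an element of $Q$. It therefore fixes all commutators in $G_1$. So $G_2$ centralizes the closed commutator subgroup $G_1'$ of $G_1$.

As $G_{\rm is}$ is topologically perfect, $G_1=G_1'Q$. The quotient of $\widehat G/C_1$ by $G_1'$ is thus profinite, and (MP) gives $Q\subset G_1'$. Hence $G_2$ also centralizes $Q$, and $Q$ is central.

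As $\Gamma_0$ varies, the groups $C_1$ have trivial intersection. Therefore $C$ is central.
\end{proof}

\bigskip
{\bf Proof of Theorem \ref{main}.}

\medskip
(2) The coverings of $X_\bbC$ obtained by shrinking $K$ extend to \'etale coverings of $\cX$. So there are surjections
$$\widehat\Gamma\to\pi_1^{\text{\'et}}(X_k)\to K,$$
where $\widehat\Gamma$ is the profinite completion. Let $H$ be a finite quotient of the middle group. By Proposition \ref{extension}, the map $\Gamma\to H$ extends to $\Gamma_r$. By Proposition \ref{CSP}, it then factors through $K$. Hence the second surjection is an isomorphism.

(1) Let $\rho:\Gamma\to H$ be a homomorphism with $|H|$ prime to $r$. To show that its kernel is a congruence subgroup we may shrink $K$, so assume that $K$ is small. Since $\cX$ is smooth and proper, Grothendieck's specialization theorem \cite[X, 3.9]{SGA} shows that $\rho$ factors through $\pi_1^{\text{\'et}}(X_k)$. By (2) it factors through $K$. \qed

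\section{Proof of Theorem \ref{main2}}

Let $X$ be Keum's plane. Its fundamental group is described in \cite[\S5]{PY} and \cite{Dz}. In the list of \cite{CS} it is $(a=7,p=2,\{7\},D_32_7)$.

Here $E=\bbQ(\sqrt{-7})$, and $D$ ramifies exactly at the two primes above $2$. So $G(\bbQ_2)$ is the group of elements of reduced norm $1$ in $\Delta$, and it contains $K_2$ as a normal subgroup of index $7$. We have
$$\pi_1(X)=G(\bbQ)\cap\prod_vK_v ,$$
where $K_v$ is hyperspecial for $v\ne2,7$ and $K_7$ is a maximal parahoric subgroup.

Replacing $K_2$ by $G(\bbQ_2)$ gives the quotient of $X$ by its automorphisms of order $7$. This quotient is birational to a $(2,3)$-elliptic surface and is simply connected \cite{K06}, \cite[\S2.1]{K17}. If $K_7$ had reductive quotient $\mathrm{PGL}_2(\bbF_7)$, the quadratic character of that group would give a connected \'etale double covering of it. Hence $K_7$ has reductive quotient $\SL_2(\bbF_7)$, and Theorem \ref{main} applies with $r=7$.

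By Theorem \ref{main} and strong approximation, the finite quotients of $\pi_1(X)$ of order prime to $7$ are the continuous finite quotients of $\prod_vK_v$ of order prime to $7$. It remains to see that $K_v$ has no non-trivial quotient of this kind for $v\ne2$.

The group $K_7$ is an extension of $\SL_2(\bbF_7)$ by a pro-$7$ group, and $\SL_2(\bbF_7)$ is generated by elements of order $7$. This settles $v=7$.

Let $v\ne2,7$, and put $\epsilon=1$ or $-1$ according as $v$ splits in $E$ or not. The group $K_v$ is $\SL_3(\bbZ_v)$ or $\SU_3(\bbZ_v)$. It is topologically perfect, and its only non-abelian composition factor is $\mathrm{PSL}_3(\bbF_v)$ or $\mathrm{PSU}_3(\bbF_v)$. So every non-trivial finite quotient of $K_v$ maps onto this simple group.

By quadratic reciprocity and Euler's criterion,
$$\epsilon=\Big(\frac{-7}{v}\Big)=\Big(\frac v7\Big)\equiv v^3\pmod 7 .$$
The simple group has order $v^3(v^2-1)(v^3-\epsilon)/\gcd(3,v-\epsilon)$, which is therefore divisible by $7$. This proves the first assertion.

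A connected \'etale covering of degree at most $6$ has monodromy group inside $S_6$, whose order is prime to $7$. That group is thus a transitive $2$-group, and the degree is $1$, $2$ or $4$. \qed

\begin{remark}
The abelianization of $K_2$ is $\mathfrak P/\mathfrak P^2\cong(\bbZ/2)^3$. So Theorem \ref{main2} gives $H_1(X,\bbZ[1/7])\cong(\bbZ/2)^3$ without a presentation of $\pi_1(X)$. This agrees with the computed value of $H_1(X,\bbZ)$ used in \cite{K17}.
\end{remark}

\section{Irregularity of coverings}

Let $Y\to X$ be as in Corollary \ref{cor}. The kernel of $\Gamma\to\mathrm{Gal}(Y/X)$ has index prime to $r$. By Theorem \ref{main} it contains a torsion-free congruence subgroup $\Gamma'$ of $G(\bbQ)$. So $Y$ is finitely covered by $Y'=\Gamma'\backslash\bbB$.

Because $D$ is a division algebra, every such congruence quotient has $b_1(Y')=0$ \cite[Theorem 15.3.1]{Ro} and Picard number $1$ \cite{BR}. Pull-back to $Y'$ is injective on rational cohomology, so the same holds for $Y$. This proves Corollary \ref{cor}.

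\begin{remark}\label{noMP}
The vanishing $b_1(Y)=0$ follows from Proposition \ref{extension} alone, without (MP) and without automorphic forms. We may assume that $K$ is small and that $X=\Gamma\backslash\bbB$. Suppose that $b_1(Y)>0$.

Dividing $\Gamma$ by the commutators and the $2^j$-th powers in $\pi_1(Y)$ gives a finite group of order prime to $r$. It has an abelian subgroup of index $\deg(Y/X)$ and of order at least $2^j$. By the specialization theorem and Proposition \ref{extension}, all these groups are quotients of $\Gamma_r$.

But $\Gamma_r$ is an irreducible lattice in $G(\bbR)\times G(\bbQ_r)$. It has finitely many subgroups of a given index, and each has finite abelianization by Margulis's normal subgroup theorem \cite{Ma}. This is a contradiction for large $j$.
\end{remark}

\end{document}
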